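\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{conj}[theo]{Conjecture}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Mot}{\operatorname{Mot}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\REnd}{\operatorname{REnd}}
\newcommand{\Cone}{\operatorname{Cone}}
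\newcommand{\colim}{\operatorname{colim}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\can}{\operatorname{can}}
\newcommand{\uprod}{\prod\nolimits_{\cU}}

\title{Generalized non-commutative degeneration theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Efimov's generalized degeneration conjecture predicted that, for small DG categories over a field of characteristic zero, a natural map from $K_n(\cB\otimes\cC)$ to $HH_{\bullet}(\cB)\otimes HC^-_{\bullet}(\cC)$ is zero for $n\leq 0.$ He proved it conditionally, and later found a counterexample. We introduce a slope filtration on Hochschild homology. We prove unconditionally, for all small DG categories and all $n\in\Z,$ that the map vanishes modulo classes of positive slope, and that this bound on slopes is optimal.

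It follows that the conjecture itself holds in all degrees for a large class of smooth DG categories which need not be compact. For arbitrary DG categories it holds in degree zero up to nilpotence, with an exponent that we determine exactly.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Throughout the paper $k$ is a field of characteristic zero. The Hodge-to-de Rham spectral sequence of a smooth projective variety over $k$ degenerates. This follows from Hodge theory, and Deligne and Illusie \cite{DI} gave a proof by reduction modulo $p.$ Kontsevich and Soibelman \cite{KS} conjectured the analogous statement for DG categories. It is now a theorem of Kaledin, with a second proof by Mathew \cite{M}. We state it in terms of the boundary map $\delta:HH_n(\cA)\to HC^-_{n+1}(\cA)$ from Hochschild homology to negative cyclic homology.

\begin{theo}\label{th:Kaledin}(\cite{Ka1}) If $\cA$ is a smooth and compact DG category over $k,$ then $\delta=0.$\end{theo}

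Efimov \cite{E1} looked for an identity which holds for all small DG categories and implies Theorem \ref{th:Kaledin}. Given $\cB$ and $\cC,$ he considered the map
$$\varphi_n=(\id\otimes\delta)\circ ch:K_n(\cB\otimes\cC)\to (HH_{\bullet}(\cB)\otimes HC^-_{\bullet}(\cC))_{n+1}.$$

\begin{conj}\label{conj:Efimov}(\cite{E1}, Conjecture 1.3) The map $\varphi_n$ is zero whenever $n\leq 0.$\end{conj}

The main theorem of \cite{E1} derives Conjecture \ref{conj:Efimov} from Theorem \ref{th:Kaledin}, which was open at the time, and from the conjecture that homotopically finite DG categories have smooth categorical compactifications. In \cite{E2} Efimov disproved both the compactification conjecture and Conjecture \ref{conj:Efimov}. The latter fails even for the class $[I_{\cA}]\in K_0(\cA\otimes\cA^{op})$ of the diagonal bimodule of a smooth DG category, a case which had been conjectured by Kontsevich. On the positive side, $\varphi_0([I_{\cA}])=0$ if $\cA$ has a smooth compactification, for example if $\cA=D^b_{coh}(X)$ \cite{E1}, \cite{E2}. Also, Theorem \ref{th:Kaledin} extends to dualizable localizing motives \cite{M}, \cite{Ra}.

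We show that an identity of the desired kind does exist. Let $D_{\bullet}(\cC)\subset HC^-_{\bullet}(\cC)$ be the image of $\delta.$ In Section \ref{sec:slopes}, after an auxiliary choice which involves only the field $k,$ we construct a graded field $\KK\supset k$ and functorial decreasing filtrations $F^{>\lambda},$ $\lambda\in\R,$ on $HH_{\bullet}(\cC)\otimes\KK$ and $D_{\bullet}(\cC)\otimes\KK.$ Informally, a class lies in $F^{>\lambda},$ or has {\it slope} greater than $\lambda,$ if its Frobenius image modulo a large prime $p$ is concentrated in Hochschild degrees far above $\lambda p.$ We denote the quotients by $F^{>\lambda}$ by $HH^{\leq\lambda}_{\bullet}(\cC)$ and $D^{\leq\lambda}_{\bullet}(\cC).$ Then $\varphi_n$ induces maps
$$\varphi_n^{\lambda,\mu}:K_n(\cB\otimes\cC)\to HH^{\leq\lambda}_{\bullet}(\cB)\otimes_{\KK}D^{\leq\mu}_{\bullet}(\cC).$$
Our main result determines when these maps vanish identically.

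\begin{theo}\label{th:main} Let $\lambda,\mu\in\R.$

1) If $\lambda+\mu\leq 0,$ then $\varphi_n^{\lambda,\mu}=0$ for all small DG categories $\cB,$ $\cC$ over $k$ and all $n\in\Z.$

2) If $\lambda+\mu>0,$ then $\varphi_0^{\lambda,\mu}\ne 0$ for some DG algebras $\cB,$ $\cC$ over $k.$\end{theo}

We give two consequences whose statements do not mention slopes. Call a DG algebra over $k$ {\it admissible} if it is quasi-isomorphic to $A\otimes_R k,$ where $R\subset k$ is a finitely generated subring and $A$ is a DG $R$-algebra such that:
\begin{itemize}
\item $A$ is smooth over $R,$ and $H^n(A)=0$ for $n\ll 0;$
\item $A$ has an additional weight grading by an abelian group (possibly the trivial one), for which each $H^n(A)_w$ is a finitely generated $R$-module.
\end{itemize}
Smooth and compact DG algebras are admissible by \cite{To}. So are quantum tori, and free algebras on finitely many closed generators of non-negative cohomological degree.

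\begin{theo}\label{th:exact} Suppose that each of $\cB,$ $\cC$ is Morita equivalent either to an admissible DG algebra or to $D^b_{coh}(X),$ with $X$ a separated scheme of finite type over $k.$ Then $\varphi_n=0$ for all $n\in\Z.$\end{theo}

In particular, Kontsevich's conjecture on $[I_{\cA}]$ holds for admissible DG algebras, with no compactification assumed. Neither smoothness nor boundedness can be omitted from the definition (Remark \ref{rem:hypotheses}). We do not know whether the model over $R$ is needed, that is, whether $\varphi_n=0$ for all smooth DG algebras over $k$ with $H^j=0$ for $j\ll 0.$

The second consequence concerns arbitrary $\cB$ and $\cC.$ A DG functor $N:\cB\otimes\cC\to\Perf(k)$ induces a pairing $\langle-,-\rangle:HH_{\bullet}(\cB)\otimes HH_{\bullet}(\cC)\to k.$ Together with a class $\alpha\in K_0(\cB\otimes\cC)$ it gives an operator
\begin{equation}\label{eq:T}T:HH_{\bullet}(\cC)\to HH_{\bullet}(\cC),\quad T(y)=(\langle-,y\rangle\otimes\id)(ch(\alpha)),\end{equation}
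where Koszul signs are understood. If $\varphi_0(\alpha)=0,$ then $\delta\circ T=0.$

\begin{theo}\label{th:nilpotence} 1) Let $\cB,$ $\cC,$ $\alpha,$ $N$ be arbitrary, and let $r$ be the rank of the tensor $\varphi_0(\alpha).$ Then $\delta\circ T^{r+1}=0.$

2) For each $r\geq 1$ there is an example in which $\varphi_0(\alpha)$ has rank $r$ and $\delta\circ T^r\ne 0.$\end{theo}

If $\cC$ is smooth and compact, we can take $\cB=\cC^{op}$ and use the diagonal bimodule for both $\alpha$ and $N.$ Then $T=\id,$ and we recover Theorem \ref{th:Kaledin}.

Our method builds on Mathew's proof \cite{M}. From it we take the use of the cyclotomic Frobenius, of B\"okstedt periodicity, and of lifts to Witt vectors. That proof compares dimensions and relies on dualizability. Neither is available here, and we use instead that the trace of a K-theory class is fixed by Frobenius. Brav, Gao and Wang \cite{BGW} have used the high connectivity of Frobenius images to show that nilpotent endomorphisms in smooth and compact categories have zero trace; this is the phenomenon that slopes measure. The operators \eqref{eq:T} come from trace-class morphisms of motives, which are studied in \cite{E3}. For ultraproducts in stable homotopy theory see \cite{BSS}.

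Section \ref{sec:DG} treats DG categories, their motives, and their models over finitely generated rings. Section \ref{sec:HH} collects facts on the mixed Hochschild complex and its topological version. In Section \ref{sec:slopes} we define slopes and give a criterion for the absence of positive ones. The vanishing statements are proved in Section \ref{sec:degeneration}, and their optimality in Section \ref{sec:optimality}.

\section{DG categories}
\label{sec:DG}

Tensor products, limits and colimits are derived. We write $\pi_d=H^{-d}$ for complexes. A complex or spectrum is {\it bounded above} if $\pi_d=0$ for $d\gg 0.$

Let $I$ be the set of subrings $R\subset k$ which are smooth over $\Z.$ They are finitely generated regular domains, so they have finite global dimension. By generic smoothness, every finitely generated subring of $k$ has a localization in $I.$ Hence $I$ is directed and has union $k.$ To {\it enlarge} $R$ means to extend scalars to a bigger element of $I.$ We denote extension of scalars by a subscript.

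The homotopically finite DG categories over $R$ are the compact objects in the $\infty$-category of small DG categories up to Morita equivalence \cite{TV}. They are closed under tensor products and extension of scalars.

\begin{prop}\label{prop:approximation} 1) Every small DG category over $k$ is Morita equivalent to a filtered colimit of DG categories $\cA_k,$ where each $\cA$ is homotopically finite over some $R\in I.$

2) Let $\cA,$ $\cA'$ be small DG categories over $R\in I,$ with $\cA$ homotopically finite. Then any Morita morphism $\cA_k\to\cA'_k$ is defined over an enlargement of $R.$\end{prop}

\begin{proof}A semi-free resolution is the union of its semi-free subcategories with finitely many objects and generators, and each of them is defined over some $R\in I.$ This gives 1). Part 2) follows from compactness, because $\cA'_k=\colim_{R'}\cA'_{R'}$ over $R.$\end{proof}

Let $U$ be the universal localizing invariant of DG categories over $R$ which commutes with filtered colimits. Its target $\Mot_R$ is the stable symmetric monoidal $\infty$-category of {\it motives} \cite{BGT}, \cite{CT}, \cite{E3}. The unit $\one$ is compact, and the groups $K_n(M):=\pi_n\Hom(\one,M)$ satisfy $K_n(U(\cA))=K_n(\cA).$ For $R\in I$ and $M\in\Mot_R$ we have
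\begin{equation}\label{eq:K_colimit}K_n(M_k)=\colim_{R'\supset R}K_n(M_{R'}),\end{equation}
since this holds for the generators $U(\cA).$ We need motives only in order to form cones and telescopes.

\begin{prop}\label{prop:coherent} Let $X$ be a separated scheme of finite type over $k.$ Then $U(D^b_{coh}(X))$ is a sequential colimit of motives of the form $\Cone(U(A)\to U(A'))_k.$ Here $A$ and $A'$ are smooth DG algebras over some $R\in I,$ bounded above and with finitely generated homology in each degree.\end{prop}

\begin{proof}First let $Y$ be proper over $k.$ Let $\omega$ be its dualizing complex, let $G$ be a generator of $D^b_{coh}(Y),$ and put $G'=\mathrm{R}\mathcal{H}om(G,\omega).$ Then $G\boxtimes G'$ generates $D^b_{coh}(Y\times Y)$ (\cite{Ro}; \cite{Lu}, Section 6). We repeat Lunts' proof of smoothness over a ring.

Spread $Y$ out to a flat proper scheme $Y_R,$ and $G$ to $G_R\in D^b_{coh}(Y_R).$ Let $\omega_R$ be the relative dualizing complex and $G'_R$ the dual of $G_R.$ Since $R$ has finite global dimension, $\RHom$ between bounded coherent complexes commutes with extension of scalars and satisfies the K\"unneth formula. So, after enlarging $R,$ the object $\Delta_*\omega_R$ lies in the thick subcategory generated by $G_R\boxtimes G'_R.$ Put $A=\REnd(G_R).$ Then $\REnd(G_R\boxtimes G'_R)=A\otimes_RA^{op},$ and
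$$\RHom(G_R\boxtimes G'_R,\Delta_*\omega_R)=\RHom(G_R\otimes G'_R,\omega_R)=\RHom(G_R,G_R)$$
is the diagonal bimodule. Thus $A$ is smooth. It is bounded above, its homology is finitely generated in each degree by properness, and $\Perf(A_k)\simeq D^b_{coh}(Y).$

Now embed $X$ as an open subscheme of a proper scheme $\bar X.$ Let $Z_j$ be the infinitesimal neighborhoods of $Z=\bar X\setminus X.$ We have $D^b_{coh}(X)=D^b_{coh}(\bar X)/D^b_{coh,Z}(\bar X)$ and $D^b_{coh,Z}(\bar X)=\colim_jD^b_{coh}(Z_j)$ (\cite{GR}, Section 7.4). Hence
$$U(D^b_{coh}(X))=\colim_j\Cone\big(U(D^b_{coh}(Z_j))\to U(D^b_{coh}(\bar X))\big).$$
For each $j,$ spread out the embedding $Z_j\subset\bar X$ and apply the above construction to both schemes. After enlarging $R,$ the direct image of the first generator lies in the thick subcategory generated by the second. This gives the morphism $U(A)\to U(A').$\end{proof}

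\section{Mixed Hochschild complex and its topological version}
\label{sec:HH}

We regard mixed complexes as complexes with an $S^1$-action. Unless another group is named, ``equivariant'' means $S^1$-equivariant. We have $\pi_{\bullet}k^{hS^1}=k[u]$ with $u\in\pi_{-2}.$ For a mixed complex $Y$ over $k,$ the triangle
$$Y^{hS^1}[-2]\stackrel{u}{\to}Y^{hS^1}\to Y$$
gives the boundary map $\delta:\pi_nY\to\pi_{n+1}Y^{hS^1}.$ We put
$$D(Y)=\im\delta=\ker u\subset\pi_{\bullet}Y^{hS^1}.$$

The mixed Hochschild complex relative to the base ring extends to a symmetric monoidal functor $C_{\bullet}$ on motives. Applying it to $\alpha\in K_n(M)$ gives a class in $\pi_nC_{\bullet}(M)^{hS^1}=HC^-_n(M),$ whose image in $HH_n(M)$ is $ch(\alpha)$ \cite{CT}. So $\varphi_n$ and $D_{\bullet}(M)=D(C_{\bullet}(M))$ are defined for motives over $k,$ and are natural.

A ($p$-typical) cyclotomic spectrum is a spectrum $X$ with an $S^1$-action and an equivariant map $\Fr:X\to X^{tC_p}.$ The target carries the residual action of $S^1/C_p\cong S^1$ \cite{NS}. Topological Hochschild homology is a symmetric monoidal, colimit-preserving functor from $\Mot_R$ to cyclotomic $THH(R)$-modules. It commutes with extension of scalars, and $THH(M)\otimes_{THH(R)}R=C_{\bullet}(M);$ see \cite{M}, Section 2. We also have the canonical map
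$$\can:X^{hS^1}\to (X^{tC_p})^{hS^1}\to X^{tC_p}.$$
Both $\Fr$ and $\can$ are compatible with products.

\begin{theo}\label{th:Bokstedt} Let $\kappa$ be a finite field of characteristic $p,$ and put $S=THH(\kappa).$

1) (B\"okstedt; \cite{NS}, Section IV.4; \cite{BMS}, Section 6.) We have $\pi_{\bullet}S=\kappa[\sigma]$ and $\pi_{\bullet}S^{hS^1}=W(\kappa)[\sigma,t]/(\sigma t-p),$ where $\sigma\in\pi_2$ and $t\in\pi_{-2}.$ The Frobenius induces an equivalence $S[\sigma^{-1}]\simeq S^{tC_p},$ and $\can(t)$ is invertible.

2) (B\"okstedt; \cite{LM}.) We have $\tau_{\leq 2p-2}THH(W(\kappa);\Z_p)=W(\kappa).$\end{theo}

Thus $\sigma$ acts equivariantly on equivariant $S$-modules, and $S/\sigma=\kappa.$ The relation $\sigma t=p$ gives $\can(\sigma)=0$ in $\pi_2S^{tC_p}.$ Consequently, for every $C_p$-equivariant $S$-module $X$ the map of spectra
\begin{equation}\label{eq:split}X^{tC_p}\to (X/\sigma)^{tC_p}\end{equation}
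has a natural retraction.

\begin{lemma}\label{lem:Kunneth} 1) If $X,$ $Y$ are bounded above mixed complexes over $k,$ then
$$\pi_{\bullet}X^{hS^1}[u^{-1}]\otimes_{k[u^{\pm1}]}\pi_{\bullet}Y^{hS^1}[u^{-1}]\cong\pi_{\bullet}(X\otimes_k Y)^{hS^1}[u^{-1}].$$

2) Let $X,$ $Y$ be equivariant $S$-modules concentrated in degrees $\leq a$ and $\leq b.$ Then $X\otimes_SY$ is concentrated in degrees $\leq a+b+3,$ and
$$\pi_{\bullet}X^{tC_p}\otimes_{\pi_{\bullet}S^{tC_p}}\pi_{\bullet}Y^{tC_p}\cong\pi_{\bullet}(X\otimes_SY)^{tC_p}.$$\end{lemma}

\begin{proof}The bound in 2) follows from the Tor spectral sequence over $\kappa[\sigma].$ Fix $Y.$ The map $X^{tC_p}\otimes_{S^{tC_p}}Y^{tC_p}\to(X\otimes_SY)^{tC_p}$ is an equivalence for $X=S,$ hence for $X=S/\sigma=\kappa.$ Both sides are exact in $X,$ and they commute with filtered colimits that are uniformly bounded above. A module concentrated in one degree is a sum of shifts of $\kappa$ with the trivial action. So the map is an equivalence for bounded $X,$ and then for $X=\colim_j\tau_{\geq-j}X.$ Since $\pi_{\bullet}S^{tC_p}$ is a graded field, 2) follows. The same argument proves 1).\end{proof}

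The next lemma is a form of the non-commutative Cartier isomorphism. For smooth and compact algebras it is \cite{M}, Proposition 2.15. It is also a counterpart of Kaledin's comparison of periodic and co-periodic cyclic homology \cite{Ka2}.

\begin{lemma}\label{lem:Cartier} If $A$ is a smooth and bounded above DG algebra over $\kappa,$ then $\Fr:THH(A)[\sigma^{-1}]\to THH(A)^{tC_p}$ is an equivalence.\end{lemma}

\begin{proof}For an $A$-bimodule $L$ there is a Frobenius map
$$\Fr_{A,L}:THH(A;L)[\sigma^{-1}]\to THH(A;L^{\otimes_Ap})^{tC_p}.$$
It is natural in the pair $(A,L),$ and it is the given map when $L=A$ (\cite{KMN}, Section 6). Both sides are exact in $L;$ for the target this holds because the cross terms are induced from the trivial group, as in \cite{NS}, Proposition III.1.1. By smoothness, it suffices to consider $L=A\otimes_{\kappa}A.$

Let $V$ be the underlying complex of $A.$ The map of pairs $(\kappa,V)\to(A,L),$ $v\mapsto 1\otimes v,$ induces equivalences $THH(\kappa;V^{\otimes j})\simeq THH(A;L^{\otimes_Aj})$ for $j\geq 1.$ So it suffices to consider $\Fr_{\kappa,V}.$ This map is an equivalence for $V=\kappa$ by Theorem \ref{th:Bokstedt}, hence for perfect $V.$ By \eqref{eq:split}, its target is a natural retract of $(V^{\otimes p})^{tC_p}.$ Therefore the target, like the source, commutes with uniformly bounded above filtered colimits in $V.$ Our $V$ is such a colimit of perfect complexes.\end{proof}

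\section{Slopes}
\label{sec:slopes}

Write $R_i$ for the ring corresponding to $i\in I.$ For each $i$ choose a maximal ideal of $R_i,$ with finite residue field $\kappa_i$ of characteristic $p_i.$ Choose a lift $R_i\to W(\kappa_i),$ which exists by smoothness. Finally, choose an ultrafilter $\cU$ on $I$ containing all the sets $\{i\mid R_i\supset R\},$ $R\in I.$ These are our auxiliary choices, and all results hold for any of them. Since $\mathbb{Q}\subset k,$ we have $p_i\to\infty$ along $\cU.$

The ultraproduct of spectra $\uprod X_i=\colim_{J\in\cU}\prod_{i\in J}X_i$ is exact, is lax symmetric monoidal, and commutes with each $\pi_d.$ If the $X_i$ are equivariant and uniformly bounded above, then
\begin{equation}\label{eq:ultra_fixed}\uprod X_i^{hS^1}\simeq\Big(\uprod X_i\Big)^{hS^1}.\end{equation}
Put $S_i=THH(\kappa_i),$ $\bar S_i=\tau_{\leq 2p_i-2}S_i,$ and
$$\bE=\uprod S_i=\uprod\bar S_i,\qquad \bE'=\uprod S_i^{tC_{p_i}},\qquad\KK=\pi_{\bullet}\bE'.$$
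The Frobenius is an equivariant ring map $\bE\to\bE',$ and it identifies $\bE'$ with $\bE[\sigma^{-1}].$ So $\KK\cong(\uprod\kappa_i)[\sigma^{\pm1}]$ is a graded field.

Let $R\subset R_i.$ By Theorem \ref{th:Bokstedt} 2), the map $THH(R)\to\bar S_i$ factors canonically as $THH(R)\to R\to W(\kappa_i)\to\bar S_i.$ These factorizations are compatible with enlarging $R.$ They give equivariant ring maps $k\to\bE\to\bE',$ where the action on $k$ is trivial. Hence equivariant modules over $\bE$ or $\bE'$ are mixed complexes over $k.$ Since $\bE'$ is even, the ring $\pi_{\bullet}\bE'^{hS^1}$ has no $u$-torsion, and its quotient by $u$ is $\KK.$ For an equivariant $\bE'$-module $Y,$ the map $\delta:\pi_{\bullet}Y\to D(Y)$ is therefore a map of graded $\KK$-vector spaces.

Let $M\in\Mot_R$ with $R\in I,$ and put $X_i=THH(M_{\kappa_i})$ for $R_i\supset R.$ The factorizations above give equivariant equivalences
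\begin{equation}\label{eq:lifting}X_i\otimes_{S_i}\bar S_i\simeq C_{\bullet}(M)\otimes_R\bar S_i\end{equation}
and an equivariant map
$$\rho:C_{\bullet}(M_k)\otimes_k\bE=THH(M)\otimes_{THH(R)}\bE\to\uprod X_i.$$
Composing with Frobenius and extending scalars, we get
$$\Phi:C_{\bullet}(M_k)\otimes_k\bE'\to\bT(M):=\uprod X_i^{tC_{p_i}}.$$
The maps $\rho$ and $\Phi$ are natural in $M$ and compatible with products. They do not change when $R$ is enlarged. For a family of integers $a=(a_i),$ let $\Phi_a$ be the composition of $\Phi$ with the map to
$$\bT_a(M):=\uprod(\tau_{\leq a_i}X_i)^{tC_{p_i}}.$$
Being equivariant, it induces two $\KK$-linear maps which commute with $\delta$:
\begin{equation}\label{eq:Phi_a}HH_{\bullet}(M_k)\otimes\KK\to\pi_{\bullet}\bT_a(M),\qquad D_{\bullet}(M_k)\otimes\KK\to D(\bT_a(M)).\end{equation}

\begin{defi}\label{defi:slopes} Let $\lambda\in\R.$

1) For $M\in\Mot_R$ with $R\in I,$ we define $F^{>\lambda}HH_{\bullet}(M)$ and $F^{>\lambda}D_{\bullet}(M)$ as the intersections of the kernels of the respective maps \eqref{eq:Phi_a} over the families $a_i=\lfloor\lambda p_i\rfloor+j,$ $j\in\Z.$

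2) For a small DG category $\cC$ over $k,$ we define $F^{>\lambda}HH_{\bullet}(\cC)\subset HH_{\bullet}(\cC)\otimes\KK$ as the sum of the images of $F^{>\lambda}HH_{\bullet}(U(\cA)).$ The sum is over all Morita morphisms $\cA_k\to\cC$ with $\cA$ homotopically finite over some $R\in I.$ The subspace $F^{>\lambda}D_{\bullet}(\cC)$ is defined in the same way.\end{defi}

These filtrations are functorial and decreasing. By Proposition \ref{prop:approximation} 2), for any small DG category $\cA$ over $R\in I$ we have
\begin{equation}\label{eq:any_model}F^{>\lambda}HH_{\bullet}(\cA_k)\subset F^{>\lambda}HH_{\bullet}(U(\cA)),\end{equation}
and similarly for $D_{\bullet}.$ So an upper bound on slopes may be checked on any model.

\begin{defi}\label{defi:tame} A motive $M$ over $R\in I$ is tame if

a) $C_{\bullet}(M)$ is bounded above, and is a direct sum of mixed complexes with finitely generated homology in each degree;

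b) for each homomorphism from $R$ to a finite field $\kappa,$ the map $\Fr:THH(M_{\kappa})[\sigma^{-1}]\to THH(M_{\kappa})^{tC_p}$ is an equivalence.\end{defi}

Tameness is preserved when $R$ is enlarged, because $R$ has finite global dimension.

\begin{prop}\label{prop:tame} If $M$ is tame, then $F^{>0}HH_{\bullet}(M)=0$ and $F^{>0}D_{\bullet}(M)=0.$\end{prop}

\begin{proof}Let $z$ be a non-zero element of $HH_{\bullet}(M_k)\otimes\KK$ or of $D_{\bullet}(M_k)\otimes\KK.$ We must find a constant $a$ with $\Phi_a(z)\ne 0.$

{\noindent\it Step 1.} We construct a map of mixed complexes $f:C_{\bullet}(M)\to P,$ with $P$ perfect over $R,$ such that $f(z)\ne 0.$

The element $z$ involves only finitely many of the summands in a). Let $H$ be their sum. As $R$ is regular of finite dimension, $H^{\vee}=\RHom_R(H,R)$ is bounded below with finitely generated homology in each degree, and $H=H^{\vee\vee}.$ Attaching finitely many free $R[S^1]$-cells, we get a map $P^{\vee}\to H^{\vee}$ whose cone is as highly connected as we like. The fiber of the dual map $H\to P$ lies in arbitrarily low degrees, and so do its homotopy fixed points. Since $z$ involves finitely many degrees of $HH_{\bullet}(M_k)$ or $D_{\bullet}(M_k),$ we can take $f$ to be the composition $C_{\bullet}(M)\to H\to P.$

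Put $P'=P\otimes_R\bE'.$ The mixed complex $P_k$ is a finite extension of shifts of $k.$ Hence $\pi_{\bullet}P_k^{hS^1}$ is finitely generated over $k[u],$ and by flatness
$$\pi_{\bullet}P'^{hS^1}=\pi_{\bullet}P_k^{hS^1}\otimes_{k[u]}\pi_{\bullet}\bE'^{hS^1}.$$
So $D(P')=D(P_k)\otimes\KK,$ and the $u$-power torsion in $\pi_{\bullet}P'^{hS^1}$ is killed by $u^m$ for some $m\geq 1.$

{\noindent\it Step 2.} We show that $f\otimes\id:C_{\bullet}(M_k)\otimes_k\bE'\to P'$ factors through $\Phi.$

By \eqref{eq:lifting} and since $P$ is perfect, we have an equivariant $\bE$-linear map
$$\uprod X_i\to\uprod(P\otimes_R\bar S_i)=P\otimes_R\bE,$$
whose composition with $\rho$ is $f\otimes\id.$ The complexes $X_i/\sigma=C_{\bullet}(M)\otimes_R\kappa_i$ lie in degrees $\leq\ell,$ with $\ell$ independent of $i.$ So $\sigma:\pi_dX_i\to\pi_{d+2}X_i$ is bijective for $d\geq\ell.$ Together with b), this gives $(\uprod X_i)\otimes_{\bE}\bE'\simeq\bT(M).$ Extending scalars, we obtain an equivariant $\bE'$-linear map $\bT(M)\to P'$ as required.

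{\noindent\it Step 3.} Put $a=\ell+2m.$ The map $X_i\to X_i/\sigma^m$ factors through $\tau_{\leq a}X_i.$ The equivariant endomorphism of $\bT(M)$ induced by $\sigma$ is multiplication by a class $\eta\in\pi_2\bE'^{hS^1}.$ Its image in $\pi_2\bE'$ is $\can(\sigma)=0,$ so $\eta$ is divisible by $u.$ By Step 2, the composition
$$C_{\bullet}(M_k)\otimes_k\bE'\xrightarrow{\Phi_a}\bT_a(M)\to\bT(M)/\eta^m\to P'/\eta^m$$
is $f\otimes\id$ followed by the projection $P'\to P'/\eta^m.$ This projection is injective on $\pi_{\bullet},$ since $\eta$ acts by zero on $\pi_{\bullet}P'.$ It is also injective on $D(P'),$ since a class which is killed by $u$ and divisible by $u^m$ is zero. Thus $\Phi_a(z)\ne 0.$\end{proof}

\section{Generalized degeneration theorem}
\label{sec:degeneration}

All our vanishing results come from the following statement about motives over a finitely generated ring.

\begin{theo}\label{th:motives} Let $R\in I,$ $M,M'\in\Mot_R,$ $n\in\Z$ and $\alpha\in K_n(M\otimes M').$ For every $\lambda\in\R,$ the image of $\varphi_n(\alpha_k)$ in
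$$\frac{HH_{\bullet}(M_k)\otimes\KK}{F^{>\lambda}HH_{\bullet}(M)}\otimes_{\KK}\frac{D_{\bullet}(M'_k)\otimes\KK}{F^{>-\lambda}D_{\bullet}(M')}$$
is zero. In particular, if $M$ and $M'$ are tame, then $\varphi_n(\alpha_k)=0.$\end{theo}

\begin{proof}The last assertion follows from the case $\lambda=0$ and Proposition \ref{prop:tame}. For the first one, fix $j,j'\in\Z$ and put $a_i=\lfloor\lambda p_i\rfloor+j,$ $b_i=\lfloor-\lambda p_i\rfloor+j'.$ Over a graded field, the tensor products of two jointly injective families of maps are jointly injective. So it suffices to prove that $(\id\otimes\delta)(\xi)=0,$ where
$$\xi=(\Phi_a\otimes\Phi_b)(ch(\alpha_k))\in\pi_{\bullet}\bT_a(M)\otimes_{\KK}\pi_{\bullet}\bT_b(M').$$
In this proof we put
$$X_i=\tau_{\leq a_i}THH(M_{\kappa_i}),\quad Y_i=\tau_{\leq b_i}THH(M'_{\kappa_i}),\quad Z_i=X_i\otimes_{S_i}Y_i,$$
and denote their ultraproducts by $\bX,$ $\bY,$ $\bZ.$ By Lemma \ref{lem:Kunneth}, each $Z_i$ lies in degrees $\leq j+j'+3,$ so \eqref{eq:ultra_fixed} applies to $\bZ.$ The same lemma shows that the product map
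\begin{equation}\label{eq:product}\pi_{\bullet}\bT_a(M)\otimes_{\KK}\pi_{\bullet}\bT_b(M')\to\pi_{\bullet}\uprod Z_i^{tC_{p_i}}\end{equation}
is injective. Here we use that finitely many linearly independent homogeneous elements of an ultraproduct have linearly independent components for $\cU$-almost all $i.$

{\noindent\it Step 1.} We compute the image of $\xi$ under \eqref{eq:product}. The class $\alpha$ gives maps of cyclotomic spectra
$$g_i:S_i[n]\to THH(M_{\kappa_i})\otimes_{S_i}THH(M'_{\kappa_i}).$$
Let $c_i$ be the image of $1$ under $g_i^{hS^1},$ and let $\bar c_i=g_i(1)$ be the underlying non-equivariant class. Then
$$\Fr(\bar c_i)=g_i^{tC_{p_i}}(1)=\can(c_i).$$
By construction of $\rho,$ we have $(\bar c_i)_i=\rho(ch(\alpha_k)).$ Let $\gamma\in\pi_n\uprod Z_i^{hS^1}=\pi_n\bZ^{hS^1}$ be the image of $(c_i)_i.$ Since $\rho$ and $\Fr$ respect products, \eqref{eq:product} sends $\xi$ to $\can(\gamma).$

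{\noindent\it Step 2.} We decompose $\gamma$ in characteristic zero. The $g_i$ and $C_{\bullet}(\alpha_k)$ are all obtained from $THH(\alpha)$ by extension of scalars. So $\gamma$ is the image of the class of $\alpha_k$ in $HC^-_n(M_k\otimes M'_k)$ under the equivariant maps
$$C_{\bullet}(M_k)\otimes_kC_{\bullet}(M'_k)\to\bX\otimes_k\bY\to\bZ.$$
If $\lambda\ne0,$ then $a_i$ or $b_i$ tends to $-\infty,$ and so $\bX=0$ or $\bY=0.$ In this case $\gamma=0,$ hence $\xi=0,$ and we are done.

Let $\lambda=0.$ Then $\bX$ and $\bY$ are bounded above. By Lemma \ref{lem:Kunneth} 1), for some $e\geq0$ there is a finite decomposition
$$u^e\gamma=\sum_s x_s\cdot y_s,\qquad x_s\in\pi_{\bullet}\bX^{hS^1},\quad y_s\in\pi_{\bullet}\bY^{hS^1}.$$
The classes $t$ of Theorem \ref{th:Bokstedt} give an element of $\pi_{-2}\bE^{hS^1}.$ It is divisible by $u,$ because $\pi_{-2}\bE=0.$ Multiplying the $x_s$ by a suitable element of $\pi_0\bE^{hS^1},$ we may therefore assume that $t^e\gamma=\sum_sx_s\cdot y_s.$

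{\noindent\it Step 3.} By \eqref{eq:ultra_fixed}, the classes $x_s$ and $y_s$ come from $\uprod X_i^{hS^1}$ and $\uprod Y_i^{hS^1},$ so we can apply $\can$ to them. Step 1 and the injectivity of \eqref{eq:product} give
$$\xi=\can(t)^{-e}\sum_s\can(x_s)\otimes\can(y_s).$$
By the definition of $\can,$ each $\can(y_s)$ lifts to $\bT_b(M')^{hS^1},$ so it is killed by $\delta.$ Hence $(\id\otimes\delta)(\xi)=0.$\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main} 1)] The filtrations are decreasing, so we may assume that $\mu=-\lambda.$ K-theory commutes with filtered colimits. By Proposition \ref{prop:approximation} and \eqref{eq:K_colimit}, any class in $K_n(\cB\otimes\cC)$ comes from $K_n(\cA\otimes_R\cA'),$ for some homotopically finite $\cA,$ $\cA'$ over $R\in I$ and Morita morphisms $\cA_k\to\cB,$ $\cA'_k\to\cC.$ Now apply Theorem \ref{th:motives} and Definition \ref{defi:slopes} 2).\end{proof}

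\begin{proof}[Proof of Theorem \ref{th:exact}] Let $A$ be the model of an admissible DG algebra. After localizing $R$ we may assume that $R\in I.$ The diagonal bimodule is compact also among weight-graded bimodules, since graded $\RHom$ is a natural direct summand of ungraded $\RHom.$ So the graded complex $C_{\bullet}(A)$ is a retract of a finite extension of copies of $A,$ shifted in degree and weight. The circle action preserves weights, and condition a) of Definition \ref{defi:tame} follows. Condition b) holds by Lemma \ref{lem:Cartier}. Hence $U(A)$ is tame.

The cones in Proposition \ref{prop:coherent} are tame as well. Indeed, condition b) passes to cones, and so does the property of being bounded above with finitely generated homology in each degree.

Thus $U(\cB)$ and $U(\cC)$ are sequential colimits of motives $M_k$ with $M$ tame. By compactness of $\one$ and \eqref{eq:K_colimit}, any class in $K_n(\cB\otimes\cC)$ comes from $K_n(M\otimes M'),$ with $M$ and $M'$ tame over some $R\in I.$ Theorem \ref{th:motives} finishes the proof.\end{proof}

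For Theorem \ref{th:nilpotence} we need one more source of tame motives.

\begin{lemma}\label{lem:telescope} Let $\alpha:\one\to M\otimes M'$ and $\beta:M\otimes M'\to\one$ be morphisms in $\Mot_R,$ $R\in I.$ Let $T':M\to M$ and $T:M'\to M'$ be the two contractions of $\alpha$ with $\beta.$ After enlarging $R,$ the telescopes $M[T'^{-1}]$ and $M'[T^{-1}]$ are tame.\end{lemma}

\begin{proof}By symmetry it is enough to consider $M'[T^{-1}].$

a) The class $ch(\alpha)$ comes from $C_{\bullet}(M)\otimes_RP$ for some perfect complex $P$ mapping to $C_{\bullet}(M').$ So the action of $T$ on $C_{\bullet}(M')$ factors non-equivariantly through $P.$ Hence $C_{\bullet}(M')[T^{-1}]$ is the telescope of an endomorphism of $P.$ After inverting a non-zero element of $R,$ the complex $P$ is a graded free module, and this endomorphism is the direct sum of an invertible and a nilpotent one. Thus $C_{\bullet}(M'[T^{-1}])$ is perfect over $R.$

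b) Fix $R\to\kappa,$ and put $X=THH(M_{\kappa}),$ $Y=THH(M'_{\kappa}),$ $Y_{\infty}=Y[T^{-1}].$ For a cyclotomic $THH(\kappa)$-module $Z,$ let $Q(Z)$ be the cone of $\Fr:Z[\sigma^{-1}]\to Z^{tC_p}.$ This is an exact functor. We have to show that $Q(Y_{\infty})=0.$

After inverting $\sigma,$ the class of $\alpha$ in $\pi_0(X\otimes_SY)$ is a finite sum $\sum_sx_s\cdot y_s,$ with $x_s\in\pi_{\bullet}X[\sigma^{-1}]$ and $y_s\in\pi_{\bullet}Y[\sigma^{-1}].$ The class of $\alpha$ in $\pi_0(X\otimes_SY)^{tC_p}$ is then $\sum_s\Fr(x_s)\cdot\Fr(y_s).$ So for $y\in\pi_{\bullet}Y[\sigma^{-1}]$ and $z\in\pi_{\bullet}Y^{tC_p}$ we have
$$Ty=\sum_s\pm\langle x_s,y\rangle y_s,\qquad Tz=\sum_s\pm\langle\Fr(x_s),z\rangle\Fr(y_s),$$
where the pairings are induced by $\beta.$ They satisfy $\Fr\langle x_s,y\rangle=\langle\Fr(x_s),\Fr(y)\rangle,$ and $\Fr$ is bijective on scalars. It follows that $T$ kills the kernel and the cokernel of $\Fr$ on homotopy groups. So $T^2=0$ on $\pi_{\bullet}Q(Y).$

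The first formula also shows that each group $\pi_dY_{\infty}[\sigma^{-1}]$ is finite. Each $\pi_dY_{\infty}^{tC_p}$ is finite by a) and \eqref{eq:split}. Hence the $2$-periodic groups $\pi_dQ(Y_{\infty})$ are finite. Since $T$ acts invertibly on them, we have $T^e=1$ on $\pi_{\bullet}Q(Y_{\infty})$ for some $e\geq1.$

On the other hand, $1-T^e$ is an automorphism of $Q(Y).$ It is also an automorphism of the fiber of $Y\to Y_{\infty},$ because $T$ is locally nilpotent on the homotopy groups of this fiber. By exactness, $1-T^e$ is an automorphism of $Q(Y_{\infty}).$ Therefore $Q(Y_{\infty})=0.$\end{proof}

\begin{proof}[Proof of Theorem \ref{th:nilpotence} 1)] The operator $T$ comes from an endomorphism of $U(\cC),$ so it acts on $D_{\bullet}(\cC)$ and commutes with $\delta.$ Since $\delta\circ T$ is a contraction of $\varphi_0(\alpha),$ the space $T(D_{\bullet}(\cC))$ has dimension at most $r.$ It is therefore enough to prove that $\delta\circ T^j=0$ for some $j.$

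As above, $\alpha$ comes from $K_0(\cA\otimes_R\cA'),$ with $\cA$ and $\cA'$ homotopically finite. By Proposition \ref{prop:approximation} 2), we may assume that the restriction of $N$ to $\cA_k\otimes\cA'_k$ is defined over $R.$ The map $HH_{\bullet}(\cA'_k)\to HH_{\bullet}(\cC)$ intertwines the two operators \eqref{eq:T}, and its image contains $\im T.$ So we may assume that $U(\cB)=M_k$ and $U(\cC)=M'_k,$ in the situation of Lemma \ref{lem:telescope}.

The operators $T$ and $T'$ on Hochschild homology have finite rank, and $\langle T'x,y\rangle=\langle x,Ty\rangle.$ Choose $j$ so that the kernels and images of their powers are constant from the $j$-th power on. Then $HH_{\bullet}(\cB)[T'^{-1}]=HH_{\bullet}(\cB)/\ker T'^j.$ The mixed complex $V=C_{\bullet}(\cC)[T^{-1}]$ has homology $\im T^j=\im T^{j+1}.$

By Lemma \ref{lem:telescope} and Theorem \ref{th:motives}, the image of $\varphi_0(\alpha)$ in $HH_{\bullet}(\cB)[T'^{-1}]\otimes D(V)$ is zero. For $y\in HH_{\bullet}(\cC),$ the functional $\langle-,T^jy\rangle$ kills $\ker T'^j.$ Contracting with it, we see that $\delta(T^{j+1}y)$ maps to zero in $D(V).$ So $D(V)=0.$

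Finally, let $V'$ be the limit of the tower $\dots\stackrel{T}{\to}C_{\bullet}(\cC)\stackrel{T}{\to}C_{\bullet}(\cC).$ By the Mittag-Leffler condition, the map $V'\to C_{\bullet}(\cC)$ identifies $\pi_{\bullet}V'$ with $\im T^j.$ So $V'\to V$ is an equivalence of mixed complexes. Hence $D(V')=0,$ and $\delta\circ T^j=0.$\end{proof}

\section{Optimality}
\label{sec:optimality}

Like the counterexamples in \cite{E2}, our examples are built from truncated polynomial algebras. For $m\geq 2$ put $P_m=\Z[x]/x^m$ and $E_m=\REnd_{P_{m+1}}(P_m).$ The module $P_m$ defines a functor $N_m:E_m\otimes P_{m+1}\to\Perf(\Z).$

\begin{lemma}\label{lem:trace_class} There is a class $\alpha_m\in K_0(E_m\otimes P_m)$ whose contraction with $N_m$ is the morphism $U(P_{m+1})\to U(P_m)$ induced by the projection.\end{lemma}

\begin{proof}We work in the derived category of the commutative ring $P_{m+1}\otimes P_m.$ Each of the complexes $P_{m+1}\otimes_{\Z[x]}P_m$ and $P_m\otimes_{\Z[x]}P_m$ has homology $P_m$ in degrees $0$ and $1.$ Let $\chi',\chi:P_m\to P_m[2]$ be their respective Postnikov classes. The natural map from the first complex to the second is the identity on $\pi_0$ and multiplication by $x$ on $\pi_1.$ Hence $\chi=x\chi',$ and $\chi^m=0.$

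So $P_m$ lies in the thick subcategory generated by $P_m\otimes_{\Z[x]}P_m.$ The latter complex is the cone of $x\otimes1-1\otimes x$ on $P_m\otimes P_m.$ Thus $P_m$ lies in the thick subcategory generated by $P_m\otimes P_m,$ which is equivalent to $\Perf(E_m\otimes P_m).$ In other words, there is $L\in\Perf(E_m\otimes P_m)$ such that $L\otimes_{E_m}P_m$ is the $P_{m+1}$-$P_m$-bimodule $P_m.$ Take $\alpha_m=[L].$\end{proof}

We use the following computation (\cite{HM}, \cite{Sp}). Let $2\leq m\leq\infty,$ where $P_{\infty}=\Z[x],$ and let $\kappa,$ $S$ be as in Theorem \ref{th:Bokstedt}. Then $THH(P_m\otimes\kappa)=\bigoplus_{w\geq0}S\otimes\Gamma_m(w),$ where $\Gamma_m(w)$ is a finite pointed $S^1$-complex, the weight $w$ part of a cyclic bar construction. The Frobenius is induced by that of $S$ and by homeomorphisms $\Gamma_m(w)\cong\Gamma_m(pw)^{C_p},$ which are compatible with the projections between the $P_m.$ We have $\Gamma_m(1)=S^1_+.$ For a prime $p>m,$ the reduced homology of $\Gamma_m(p)$ is free and lies in degrees $2d$ and $2d+1,$ where $d=\lfloor(p-1)/m\rfloor.$

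\begin{proof}[Proof of Theorem \ref{th:main} 2)] Let $B$ be the Connes--Tsygan operator on $HH_{\bullet}.$ The projection $HC^-_{\bullet}\to HH_{\bullet}$ sends $\delta y$ to $By,$ and its restriction to $D_{\bullet}$ respects the slope filtrations. So it suffices to find $\alpha$ such that $(\id\otimes B)(ch(\alpha))$ is non-zero in $HH^{\leq\lambda}_{\bullet}(\cB)\otimes_{\KK}HH^{\leq\mu}_{\bullet}(\cC).$ Since $ch(\alpha)$ lifts to $HC^-_0,$ this element equals $-(B\otimes\id)(ch(\alpha)).$ The problem is thus symmetric in the two factors, and we may assume that $\mu>0.$

Choose integers $q\geq1$ and $m\geq2$ with
$$-\lambda<\frac{2q}{m+1}<\frac{2q}{m}<\mu.$$
Put $\cB=(E_m^{\otimes q})_k,$ $\cC=(P_m^{\otimes q})_k,$ $\cC'=(P_{m+1}^{\otimes q})_k$ and $\alpha=\alpha_m^{\otimes q}.$ Let $y\in HH_0(\cC)$ and $y'\in HH_0(\cC')$ be the classes of $x^{\otimes q}.$ The functor $N_m^{\otimes q}$ pairs $HH_{\bullet}(\cB)$ with $HH_{\bullet}(\cC').$ By Lemma \ref{lem:trace_class}, the contraction of $(\id\otimes B)(ch(\alpha))$ with $y'$ is $\pm By.$ It remains to check two statements:

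(i) the functional $\langle-,y'\rangle$ kills $F^{>\lambda}HH_{\bullet}(\cB);$

(ii) $By\notin F^{>\mu}HH_{\bullet}(\cC).$

By \eqref{eq:any_model} we can use the given models over $\Z.$ We omit the index $i$ and assume that $p$ is large.

(i) The class $\rho(y')$ has weight $(1,\dots,1).$ So $\Phi(y')$ comes from the Tate construction of $S\otimes\Gamma_{m+1}(p)^{\wedge q}.$ This module lies in degrees $\geq 2q\lfloor(p-1)/(m+1)\rfloor>-\lambda p.$ If $z\in F^{>\lambda}HH_{\bullet}(\cB),$ then $\Phi(z)$ comes from the Tate construction of $\tau_{>\lfloor\lambda p\rfloor}THH(E_m^{\otimes q}\otimes\kappa).$ Hence the element $\langle z,y'\rangle=\langle\Phi(z),\Phi(y')\rangle$ of $\KK$ comes from the Tate construction of $\tau_{>0}S.$ The map $\tau_{>0}S\to S$ is identified with $\sigma:S[2]\to S,$ and $\can(\sigma)=0.$ Thus $\langle z,y'\rangle=0.$

(ii) Put $X(w)=S\otimes\Gamma_m(w)^{\wedge q}.$ We claim that $\Fr:X(1)[\sigma^{-1}]\to X(p)^{tC_p}$ is injective on homotopy groups. With $\infty$ in place of $m,$ this follows from Lemma \ref{lem:Cartier} for the polynomial algebra. The map of finite $C_p$-complexes $\Gamma_{\infty}(p)^{\wedge q}\to\Gamma_m(p)^{\wedge q}$ is a homeomorphism on fixed points. So it induces an equivalence on $(S\otimes-)^{tC_p},$ and the claim follows.

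The class $\rho(By)\in\pi_1X(1)$ is that of the diagonal circle in $(S^1)^q,$ so it is not $\sigma$-torsion. By the claim and \eqref{eq:split}, its Frobenius has non-zero image in $(X(p)/\sigma)^{tC_p}.$ The module $X(p)/\sigma$ lies in degrees $\leq 2qp/m+q\leq\lfloor\mu p\rfloor.$ So the projection $THH(P_m^{\otimes q}\otimes\kappa)\to X(p)/\sigma$ factors through $\tau_{\leq\lfloor\mu p\rfloor}.$ Hence $\Phi_a(By)\ne0$ for $a_i=\lfloor\mu p_i\rfloor.$\end{proof}

\begin{proof}[Proof of Theorem \ref{th:nilpotence} 2)] Extend scalars to $k$ and keep the same notation. Let $x_m\in HH_0(P_m)$ be the class of $x.$ The weight one part of $HH_{\bullet}(P_m)$ has basis $x_m,$ $Bx_m,$ with $\delta x_m\ne0$ and $\delta Bx_m=0.$ The automorphism $\theta:x\mapsto2x$ acts in weight $w$ by $2^w.$

Choose an integer polynomial $h$ with $h(2)\ne0,$ such that $h(2^w)=0$ for every weight $w\ne1$ occurring in the second factor of $ch(\alpha_2),\dots,ch(\alpha_{r+1}).$ Put
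$$\cB=\prod_{m=2}^{r+1}E_m,\qquad\cC=\prod_{m=2}^{r+2}P_m,\qquad\alpha=\sum_{m=2}^{r+1}(\id\otimes h(\theta))(\alpha_m),$$
where $h(\theta)$ is formed in the endomorphism ring of $U(P_m).$ Let $N$ be $N_m$ on $E_m\otimes P_{m+1}$ and zero on the other factors. By Lemma \ref{lem:trace_class}, we have $Tx_{m+1}=h(2)x_m.$ Therefore $\varphi_0(\alpha)=\sum_{m=2}^{r+1}e_m\otimes\delta x_m$ with non-zero $e_m\in HH_0(E_m),$ and this tensor has rank $r.$ Finally, $\delta T^r(x_{r+2})=h(2)^r\delta x_2\ne0.$\end{proof}

\begin{remark}\label{rem:hypotheses}\rm Let $\cC=k[y],$ which is admissible, and $\cB=k[x]/x^2.$ The class $[1+xy]\in K_1(\cB\otimes\cC)$ has Chern character $\pm(y\,dx+x\,dy),$ so its image under $\varphi_1$ is $\pm dx\otimes\delta y\ne0.$ Here $\cB$ satisfies all conditions of admissibility except smoothness. The class lifts to $K_1(\cB'\otimes\cC),$ where $\cB'=k\langle x,z\rangle$ with $dz=x^2,$ so $\varphi_1\ne0$ for $\cB'$ too. The algebra $\cB'$ satisfies all conditions except boundedness.\end{remark}

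\end{document}
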